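\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathbf k}

\begin{document}

\title[Approximation of currents on abelian varieties]{On the approximation of positive closed currents by curves on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a positive closed current of bidimension $(1,1)$ on a complex abelian variety. We prove that $T$ is a weak limit of positive multiples of irreducible algebraic curves, provided that its class is a real combination of classes of curves. This establishes Demailly's Hodge conjecture for positive currents in bidimension $(1,1)$, on abelian varieties of any dimension and on the manifolds which they finitely cover.

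\par The main step concerns families. We show that a curve whose class is proportional to a power of the polarization is a limit of effective real cycles lying on any sequence of polarized abelian varieties tending to the given one. For instance, an Abel--Jacobi curve is a limit of normalized curves on very general principally polarized abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective manifold of dimension $n$. By a \emph{cycle} on $X$ we mean a current
\begin{equation}\label{e:cycle}
Z=\sum_{\ell=1}^N c_\ell\,[C_\ell]\,,
\end{equation}
where $c_\ell\in\R$ and the $C_\ell\subset X$ are irreducible algebraic curves. It is \emph{effective} if all $c_\ell\geq0$. The classes of cycles form a subspace $N_1(X)$ of $H_2(X,\R)\simeq H^{2n-2}(X,\R)$. By the Lefschetz theorems, this is the real span of the rational classes of type $(n-1,n-1)$. We write $\mathcal C(X)$ for the weak closure of the cone of effective cycles. Any $T\in\mathcal C(X)$ is a positive closed current of bidimension $(1,1)$ whose class $\{T\}$ lies in $N_1(X)$. We prove the converse on abelian varieties.

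\begin{Theorem}\label{T:main}
Let $A$ be an abelian variety and $T$ a positive closed current of bidimension $(1,1)$ on $A$ with $\{T\}\in N_1(A)$. Then there exist irreducible algebraic curves $C_j\subset A$ and numbers $c_j>0$ such that $c_j[C_j]\to T$ weakly on $A$.
\end{Theorem}

\par Nothing is assumed about the regularity or the structure of $T$. The theorem applies, for example, to $\omega^{n-1}$ for every balanced metric $\omega$ such that $\{\omega^{n-1}\}$ is rational. The condition on the class is a genuine restriction: $H^{n-1,n-1}(A)$ has dimension $n^2$, while $N_1(A)$ is a line when $A$ is very general.

\par The problem goes back to Demailly \cite{D82}. He asked whether a strongly positive closed current of bidimension $(p,p)$ on $X$, with class in the real span of the Hodge classes, is a limit of effective real $p$-cycles. He proved this for $p=n-1$ and showed that in general it implies the Hodge conjecture \cite[Th\'eor\`emes 1.9, 1.10]{D82}. For versions with control of the supports when $p=n-1$ see \cite{DS95,G99}. In higher codimension, Coman and Marinescu \cite{CM13} obtained the approximation for wedge powers $c_1(L,h)^k$ of curvature currents. On the other hand, Babaee and Huh \cite{BH17} found a counterexample with $p=2$ on a toric fourfold, and Adiprasito and Babaee \cite{AB19} gave counterexamples for all $2\leq p\leq n-2$. These rest on the Hodge index theorem and do not concern $p=1$. To our knowledge, Theorem \ref{T:main} is new for all $n\geq3$. Together with Demailly's theorem, it answers his question in every bidimension on abelian threefolds.

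\par The result passes to finite images, ramified or not.

\begin{Theorem}\label{T:quot}
The conclusion of Theorem \ref{T:main} holds on every projective manifold $X$ for which there is a finite surjective morphism from an abelian variety onto $X$.
\end{Theorem}

\par This covers \'etale quotients of abelian varieties, symmetric powers of elliptic curves, and products of these with projective spaces.

\par Theorems \ref{T:main} and \ref{T:quot} are proved in Section \ref{S:proofs}. We first approximate $T$ by the image of a compact Riemann surface $\Sigma$ under an almost holomorphic map. This is a form of polyhedral approximation \cite[4.2.24]{F69}; a result of this kind on almost complex manifolds is due to Cattalani \cite{Ca23}. One cannot expect to make the map holomorphic by moving $\Sigma$. If $\Sigma$ has genus $g$, this imposes about $ng$ conditions on $3g-3$ moduli. However, the Jacobian of $\Sigma$ can be moved to nearby abelian varieties which do map onto $A$. They need not be Jacobians, so we must find curves in them which replace $\Sigma$. This is the purpose of Section \ref{S:fam}, where we prove the following:

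\begin{Theorem}\label{T:def}
Let $M$ be a real torus of dimension $2g\geq4$ and $\theta$ an invariant $2$-form on $M$ with integral periods. Let $I_j\to I$ be invariant complex structures on $M$ for all of which $\theta$ is a K\"ahler form. If $Z$ is an effective cycle on $(M,I)$ whose class is proportional to $\{\theta^{g-1}\}$, then there exist effective cycles $Z_j$ on $(M,I_j)$ such that $Z_j\to Z$ weakly on $M$.
\end{Theorem}

\par This contrasts with Matsusaka's criterion \cite{M59}, by which an effective \emph{integral} cycle of the minimal class exists only on products of Jacobians. The proof of Theorem \ref{T:def} is by duality. From a form separating $Z$ from the limits of cycles we build a function on the points of $(M,I)$ over a function field. Tate's limiting process for canonical heights turns it into a quadratic form, which is then shown to depend only on homology classes. The last point uses the homomorphism attached to a curve in \cite{M59}, and is close to Beauville's results on Chow groups \cite{B86}. In Lemma \ref{L:convex} we borrow from Burkholder \cite{Bu84} the idea of encoding a stopped random walk in a convexity inequality.

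\section{Proofs of Theorems \ref{T:main} and \ref{T:quot}}\label{S:proofs}

\par We fix some notation. We use $dd^c=\frac{i}{\pi}\,\partial\overline\partial$. For a $2$-dimensional current $S$ of finite mass on a compact manifold, put
$$\|S\|=\sup\big\{|\langle S,\varphi\rangle|:\ \|\varphi\|_{C^1}\leq1\big\}\,,$$
and let $\dist$ be the associated distance. It induces the weak topology on sets of bounded mass, hence also on the cone of positive currents. Let $\mathcal I(X)\subset\mathcal C(X)$ be the closure of the set of currents $c\,[C]$, where $c>0$ and $C$ is an irreducible curve. Both $\mathcal I$ and $\mathcal C$ are preserved by direct images under morphisms.

\par Given an algebraic subset $Y\subset X$ and a K\"ahler form $\omega$, we patch with a partition of unity the forms $\sum_\ell(|h_\ell|^2\omega+i\,dh_\ell\wedge d\overline h_\ell)$, where the $h_\ell$ are local generators of the ideal of $Y$. This gives a smooth semipositive $(1,1)$ form $\nu_Y$ on $X$. The nonzero vectors on which it vanishes are exactly the Zariski tangent vectors of $Y$.

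\par We shall use the following consequence of the approximation theorem for divisors.

\begin{Lemma}\label{L:ci}
Let $Y$ be a projective manifold of dimension $m\geq2$. If $\Omega_1,\dots,\Omega_{m-1}$ are smooth closed semipositive $(1,1)$ forms with classes in $NS(Y)\otimes\R$, then $\Omega_1\wedge\ldots\wedge\Omega_{m-1}\in\mathcal I(Y)$.
\end{Lemma}

\begin{proof}
By approximation and scaling we may assume that the $\Omega_i$ are curvature forms of positive line bundles $L_i$. By \cite[Theorem 1.2]{CM13} with $k=1$ (see also \cite{D82,SZ99}), we have $\Omega_1=\lim p_j^{-1}[\sigma_j=0]$ with $\sigma_j\in H^0(Y,L_1^{p_j})$ and $p_j\to\infty$. After a small perturbation of $\sigma_j$, its divisor is smooth and connected by Bertini's theorem. We restrict the remaining forms to it and argue by induction on $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Write $A=V/\Lambda$, where we may assume $n=\dim A\geq2$. Fix an invariant K\"ahler form $\omega$ with class in $NS(A)\otimes\R$ and $\int_A\omega^n=1$. We regularize $T$ by convolution, add a small multiple of $\omega^{n-1}$, and then add a much smaller invariant form with class in $N_1(A)$. Since $\mathcal I(A)$ is closed, we may thus assume that $T$ is smooth and strictly positive and that $\{T\}$ is rational.

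\par For a $V$-valued $1$-form $\xi=\xi'dz+\xi''d\overline z$ on a compact connected Riemann surface $\Sigma$, let $|\xi|^2$ denote the $2$-form $(|\xi'|^2+|\xi''|^2)\frac i2\,dz\wedge d\overline z$. Thus a map $f:\Sigma\to A$ satisfies
\begin{equation}\label{e:energy}
|df|^2=f^*\omega+2\,|\overline\partial f|^2 .
\end{equation}
If $f$ is smooth and $\eta$ is a holomorphic $V$-valued $1$-form on $\Sigma$, we set
$$\mathcal E(f,\eta)=\int_\Sigma\big(|df-\eta|^2+|dd^cf|\big)\,.$$
We define $\{\eta\}\in\bigwedge^2_\R V=H_2(A,\R)$ by $\langle\{\eta\},\varphi\rangle=\int_\Sigma\eta^*\varphi$ for invariant $2$-forms $\varphi$. This bivector is of type $(1,1)$. The argument has three steps.

\smallskip

\par{\em Step 1.} We construct triples $(\Sigma_k,f_k,\eta_k)$ as above and rational numbers $t_k>0$ such that
\begin{equation}\label{e:step1}
\|t_k(f_k)_*[\Sigma_k]-T\|\to0\,,\qquad t_k\,\mathcal E(f_k,\eta_k)\to0\,,\qquad t_k\{\eta_k\}=\{T\}\,.
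\end{equation}

\par Let $e_1,\dots,e_{2n}$ be a basis of $\Lambda$, and view $T$ as a smooth field of positive bivectors $\sum_{r<s}T^{rs}e_r\wedge e_s$. At each point it is a sum of bivectors $w\wedge iw$. Let $\varepsilon>0$. Using a partition of unity and the density of $\Lambda\otimes\Q$ in $V$, we find finitely many smooth functions $c_a\geq0$ on $A$ and vectors $u_a,v_a\in\Lambda$ such that, pointwise,
\begin{equation}\label{e:dec}
\Big|T-\sum_ac_a\,u_a\wedge v_a\Big|\leq\varepsilon\,,\qquad\sum_ac_a\big(|u_a\wedge v_a|-\omega(u_a,v_a)\big)\leq\varepsilon\,.
\end{equation}

\par By a chain we mean a finite real combination of oriented affine triangles in $V$, possibly of zero area, with the simplicial boundary operator. Chains in $A$ are taken modulo translations by $\Lambda$. The image of a chain $\rho$ under $y\mapsto x+hy$ is denoted by $\rho^{x,h}$. Let
$$\square(u,v)=[0,u,u+v]+[0,u+v,v]\,.$$
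For $w\in\Lambda$ choose a chain $\rho_w$ whose boundary is the difference between $[0,w]$ and a path with steps $\pm e_r$. For $u,v\in\Lambda$ there is then a combination $\kappa$ of lattice translates of the squares $\square(e_r,e_s)$ such that
$$z(u,v)=\square(u,v)-\big(\rho_u-\rho_u^{v,1}\big)+\big(\rho_v-\rho_v^{u,1}\big)-\kappa$$
has zero boundary in $V$. Constant forms integrate to zero on $z(u,v)$. Hence the coefficients in $\kappa$ of the translates of $\square(e_r,e_s)$ add up to $(u\wedge v)^{rs}$.

\par Let $1/h$ be a large integer and let $x$ range over $h\Lambda/\Lambda$. Give the square $\square(e_r,e_s)^{x,h}$ as coefficient the integral of the $(2n-2)$-form $T$ over the dual cell, which is $h^{2n-2}(T^{rs}(x)+O(h))$. Since $dT=0$, the resulting chain $\Pi_0$ in $A$ has zero boundary. So does
$$\Pi=\Pi_0+h^{2n-2}\sum_{a,x}c_a(x)\,z(u_a,v_a)^{x,h}=h^{2n-2}\sum_{a,x}c_a(x)\,\square(u_a,v_a)^{x,h}+\Pi_1\,.$$
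After collecting terms in $\Pi_1$, the chains $\rho_w^{x,h}$ have coefficients $O(h^{2n-1})$, because the $c_a$ are smooth. By \eqref{e:dec}, the squares $\square(e_r,e_s)^{x,h}$ have coefficients $h^{2n-2}(O(\varepsilon)+O(h))$. So for $h$ small enough the weighted area of $\Pi_1$ is $O(\varepsilon)$. Using \eqref{e:dec} again, we see that $\|\Pi-T\|=O(\varepsilon)$ and that the weighted area of $\Pi$ is $\int_\Pi\omega+O(\varepsilon)$.

\par The condition $\partial\Pi=0$ is a linear system over $\Q$. We may therefore assume that $\Pi$ is a sum of oriented triangles multiplied by a rational number $t>0$. Gluing the cancelling edges in pairs gives a closed oriented surface $\Sigma$ with a piecewise affine map $f:\Sigma\to A$. We make $\Sigma$ connected by inserting thin piecewise affine tubes, which changes the area as little as we wish. On each triangle, add a small multiple of the equilateral metric to the pull-back of the metric of $A$. This defines a flat cone metric on $\Sigma$, hence a complex structure. Its area is close to that of $f$, and $f$ is $1$-Lipschitz for it. By \eqref{e:energy}, and after smoothing $f$ in $C^0\cap W^{1,2}$, we obtain
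\begin{equation}\label{e:almost}
\|t\,f_*[\Sigma]-T\|=O(\varepsilon)\,,\quad t\int_\Sigma|\overline\partial f|^2=O(\varepsilon)\,,\quad t\int_\Sigma|df|^2=O(1)\,.
\end{equation}

\par Next we make $dd^cf$ small. Choose a smooth area form $\mu\geq|df|^2$ with $t\int\mu=O(1)$, and let $v:\Sigma\to V$ minimize
$$\int_\Sigma|\overline\partial(f+v)|^2+\int_\Sigma|v|^2\mu\,.$$
Then $v$ is smooth and $f'=f+v$ satisfies $dd^cf'=\frac2\pi\,v\,\mu$. Comparison with $v=0$ shows that $t\int|\overline\partial f'|^2$ and $t\int|v|^2\mu$ are $O(\varepsilon)$. So is $t\int|dv|^2=2t\int|\overline\partial v|^2$. By the Cauchy--Schwarz inequality,
$$t\int_\Sigma|dd^cf'|=O(\sqrt\varepsilon)\,,\qquad\|t\,f'_*[\Sigma]-T\|=O(\sqrt\varepsilon)\,.$$

\par Finally, write $\partial f'=\eta+\partial w$ with $\eta$ holomorphic and $w:\Sigma\to V$. The $(0,1)$-form $\overline\partial f'-\overline\partial w$ is closed, hence orthogonal to $\overline\partial w$. Therefore $\int|\partial w|^2=\int|\overline\partial w|^2\leq\int|\overline\partial f'|^2$, and $t\int|df'-\eta|^2=O(\varepsilon)$. It follows that $t\{\eta\}\to\{T\}$ as $\varepsilon\to0$. Both bivectors are Hermitian forms on $V^*$, and $\{T\}$ is positive definite. So we can achieve $t\{\eta\}=\{T\}$ by composing $\eta$ with an element of $GL_\C(V)$ that tends to the identity. This proves \eqref{e:step1}.

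\smallskip

\par{\em Step 2.} We show that there are constants $c_0$ and $K_\delta$, $0<\delta<1$, independent of $(\Sigma,f,\eta)$, such that
\begin{equation}\label{e:stab}
\dist\big(f_*[\Sigma],\mathcal I(A)\big)\leq c_0\,\delta\int_\Sigma|\eta|^2+K_\delta\,\mathcal E(f,\eta)
\end{equation}
whenever the periods of $\eta$ lie in $\Lambda\otimes\Q$.

\par By Yau's theorem \cite{Y78} there is a K\"ahler form $\omega_U=\omega+dd^cU$ on $A$ whose volume form is concentrated near the origin, in the sense that $\int_Ad(y,0)\,\omega_U^n(y)\leq\delta$. On $\Sigma\times A$, with points $(w,x)$, put
$$y=x-f(w)\in A\,,\qquad\zeta=dx-\eta\,,\qquad\tau=df-\eta\,,$$
so that $dy=\zeta-\tau$. For some integer $N>0$, the form $N\zeta$ is the differential of a morphism $\Phi:\Sigma\times A\to A$. Hence $\zeta^*\omega=N^{-2}\Phi^*\omega$ has its class in $NS(\Sigma\times A)\otimes\R$. Let $\Omega_0$ be the semipositive form obtained by pulling back the value of $\omega_U$ at $y$ by the linear map $\zeta$. By the chain rule,
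$$\zeta^*\omega+dd^c(U\circ y)=\Omega_0+R\,,$$
where the Hermitian form $R$ is bounded by a constant, depending on $U$, times $|\zeta|\,|\tau|+|\tau|^2+|dd^cf|$. Thus
$$\pm R\leq\delta\,\Omega_0+K'_\delta\big(|\tau|^2+|dd^cf|\big)\,.$$
Take a smooth form $\sigma>K'_\delta(|\tau|^2+|dd^cf|)$ on $\Sigma$. Then $\Omega=\zeta^*\omega+dd^c(U\circ y)+\sigma$ is closed and
$$(1-\delta)\,\Omega_0\leq\Omega\leq(1+\delta)\,\Omega_0+2\sigma\,.$$
If $\pi$ is the projection to $A$, Lemma \ref{L:ci} gives $\pi_*\Omega^n\in\mathcal I(A)$.

\par The product of $\Omega_0^n$ with any component of $\zeta$ or $\overline\zeta$ vanishes. So for a $2$-form $\varphi$ on $A$,
$$\langle\pi_*\Omega_0^n,\varphi\rangle=\int_{y\in A}\Big(\int_{w\in\Sigma}\eta^*\varphi_{f(w)+y}\Big)\,\omega_U^n(y)\,.$$
Consequently $\|\pi_*\Omega_0^n-f_*[\Sigma]\|$ is at most a constant times $\int(\delta|\eta|^2+|\eta|\,|\tau|+|\tau|^2)$. Moreover $\sigma^2=0$, and
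$$\int\Omega_0^n\wedge\pi^*\omega=\int_\Sigma|\eta|^2\,,\qquad\int\sigma\wedge\Omega_0^{n-1}\wedge\pi^*\omega=\int_\Sigma\sigma\,.$$
The two bounds on $\Omega$ then show that the mass of $\pi_*\Omega^n-\pi_*\Omega_0^n$ is at most a constant times $\delta\int|\eta|^2+\int\sigma$. Letting $\int\sigma$ decrease to $K'_\delta\,\mathcal E(f,\eta)$, we get \eqref{e:stab}.

\smallskip

\par{\em Step 3.} We show that \eqref{e:stab} still holds, with the same constants, if we assume instead that the bivector $\{\eta\}$ is rational and nondegenerate.

\par Let $g$ be the genus of $\Sigma$ and $H=H_1(\Sigma,\Z)$. Write the Jacobian of $\Sigma$ as $(M,I)$, where $M=H_\R/H$, and let $\theta$ be its principal polarization. The form $\eta$ is induced by a $\C$-linear map $\ell:(H_\R,I)\to V$, which is onto since $\{\eta\}$ is nondegenerate. In particular $g\geq2$, and we regard $\Sigma$ as embedded in $M$. Its class is the bivector $\varpi$ dual to $\theta$. By Poincar\'e's formula it is proportional to $\{\theta^{g-1}\}$. We have $\ell_*\varpi=\{\eta\}$.

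\par Thus the transpose of $\ell$ is a real symplectic embedding between two symplectic spaces defined over $\Q$. A rational embedding between them also exists. By Witt's theorem we can write $\ell=\ell_0\phi$, with $\ell_0$ rational and $\phi\in Sp(H_\R)$. Choose $\phi_j\in Sp(H_\Q)$ tending to $\phi$, and set
$$\psi_j=\phi^{-1}\phi_j\,,\qquad\ell_j=\ell_0\phi_j=\ell\,\psi_j\,,\qquad I_j=\psi_j^{-1}I\,\psi_j\,.$$
Then $I_j\to I$ and $\theta$ is K\"ahler for $I_j$. The maps $\ell_j$ tend to $\ell$, are rational, and are $\C$-linear for $I_j$.

\par By Theorem \ref{T:def} there are effective cycles $Z_j\to[\Sigma]$ on $(M,I_j)$. Since $\int_{Z_j}\nu_\Sigma\to0$, we can choose a component $C_j$ of $Z_j$ and $c_j>0$ with
$$c_j\int_{C_j}\theta=\int_\Sigma\theta\,,\qquad\limsup_{j\to\infty}\,c_j\int_{C_j}\nu_\Sigma\leq0\,.$$
Let $m_j$ be the image of the measure $c_j\,\theta|_{C_j}$ under the map $x\mapsto(x,T_xC_j)$ to the bundle of oriented real $2$-planes of $M$. Any limit $m$ of the $m_j$ is carried by $I$-complex lines. By the last inequality it is carried by the tangent lines of $\Sigma$. The corresponding limit of $c_j[C_j]$ is the current $\varphi\mapsto\int(\varphi/\theta)\,dm$. As this current is closed, $m$ is a constant multiple of the lift of $\theta|_\Sigma$, and the normalization shows that the constant is $1$. Hence $m_j$ converges to this lift.

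\par The map $f$ is the sum of a homomorphism $M\to A$ and of a smooth function $\Sigma\to V$, so it extends smoothly to $M$. Let $f_j$ and $\eta_j$ be the map and the holomorphic $1$-form induced on the normalization of $C_j$ by this extension and by $\ell_j$. The periods of $\eta_j$ lie in $\Lambda\otimes\Q$, so \eqref{e:stab} holds for $(f_j,\eta_j)$. The densities of $|\eta_j|^2$, $|df_j-\eta_j|^2$ and $|dd^cf_j|$ with respect to $\theta$ are fixed continuous functions of $(x,T_xC_j,I_j,\ell_j)$. Multiplying by $c_j$ and letting $j\to\infty$, we obtain \eqref{e:stab} for $(f,\eta)$.

\par We now apply this to the triples of Step 1. Since $t_k\int|\eta_k|^2=\int T\wedge\omega$, \eqref{e:step1} gives
$$\dist(T,\mathcal I(A))\leq c_0\,\delta\int_AT\wedge\omega$$
for every $\delta\in(0,1)$. Hence $T\in\mathcal I(A)$.
\end{proof}

\begin{Remark}
The hypothesis on $\{T\}$ enters through the rationality of $\{\eta\}$ in Step 3. The individual periods of $\eta$ are not controlled, and the Jacobian of $\Sigma$ need not admit any nonzero homomorphism to $A$.
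\end{Remark}

\begin{proof}[Proof of Theorem \ref{T:quot}]
Let $\pi:A\to X$ be finite and surjective. By \cite{DS07}, the pull-back of forms extends to a local, weakly continuous operator on positive closed currents. By \cite{DS04}, $T$ is a difference of two limits of smooth positive closed forms. Hence $\{\pi^*T\}=\pi^*\{T\}\in N_1(A)$ and $\pi_*\pi^*T=(\deg\pi)\,T$. Theorem \ref{T:main} gives $\pi^*T\in\mathcal I(A)$, so $T\in\mathcal I(X)$.
\end{proof}

\section{Approximation of curves in families of abelian varieties}\label{S:fam}

In this section we prove Theorem \ref{T:def}. From Section \ref{S:proofs} we use only the notation and Lemma \ref{L:ci}. Our standing assumptions are:

\smallskip

(A) $M,\theta,I,I_j$ are as in Theorem \ref{T:def}, and $B=(M,I)$, $B_j=(M,I_j)$.

\smallskip

(B) $\mathcal Z$ is the real vector space of cycles on $B$, and $\mathcal R$ is the set of weak limits on $M$ of sequences $S_j\in\mathcal C(B_j)$.

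\smallskip

\par Equivalently, $S\in\mathcal R$ means that $\dist(S,\mathcal C(B_j))\to0$. So $\mathcal R$ is a closed convex cone of positive currents on $B$. It is stable under pull-back by the multiplication maps $[m]$, $m\in\Z\setminus\{0\}$, which are \'etale morphisms of each $B_j$. We have to show that $Z\in\mathcal R$.

\par We will regularize divisors in the usual way. Let $D$ be an effective $\Q$-divisor on a projective manifold, whose class contains a smooth semipositive form $\vartheta$. Write $mD=\{\sigma=0\}$ and give $\mathcal O(mD)$ a metric of curvature $m\vartheta$. Then the forms
\begin{equation}\label{e:reg}
\vartheta+\frac1{2m}\,dd^c\log\big(|\sigma|^2+\varepsilon\big)
\end{equation}
are semipositive and tend to $[D]$ as $\varepsilon\searrow0$. They are K\"ahler if $\vartheta$ is.

\begin{Lemma}\label{L:start}
Any finite set of curves in $B$ is contained in the support of a cycle $G\in\mathcal Z\cap\mathcal R$ whose class is a positive multiple of $\{\theta^{g-1}\}$.
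\end{Lemma}

\begin{proof}
Let $L$ be a line bundle on $B$ with curvature $\theta$. For $p$ large there are sections $\sigma_1,\dots,\sigma_{g-1}$ of $L^p$ which vanish on the given curves and whose divisors meet properly. Let $G$ be their intersection cycle. The Monge--Amp\`ere operator is continuous along decreasing sequences in this situation \cite[\S2]{D93}. So by \eqref{e:reg}, $G$ is a limit of products of K\"ahler forms $p\theta+dd^cu_i$. Let $dd^c_j$ denote the operator of $B_j$. For fixed $u_i$ and large $j$, the forms $p\theta+dd^c_ju_i$ are K\"ahler on $B_j$, and their product lies in $\mathcal C(B_j)$ by Lemma \ref{L:ci}. Hence $G\in\mathcal R$.
\end{proof}

\par Let $W,F\subset B$ be irreducible curves, possibly equal, with a common point $o$. Let $w_0\in\widetilde W$ and $y_0\in\widetilde F$ be points over $o$ in the normalizations, and put $s(x,y)=x+y-o$. Suppose that $D$ is an effective $\Q$-divisor on $\widetilde W\times\widetilde F$ cohomologous to
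$$D_0=a\,\widetilde W\times\{y_0\}+b\,\{w_0\}\times\widetilde F\,,$$
where $a,b\geq0$ are rational and $a+b>0$. We call the cycle
$$\rho=s_*[D]-a[W]-b[F]$$
an \emph{exchange}. The next lemma says that an exchange can be performed on two components of a cycle of $\mathcal R$ without disturbing the others.

\begin{Lemma}\label{L:exchange}
Let $S\in\mathcal Z\cap\mathcal R$ contain $W$ and $F$ with multiplicities $m_W,m_F>0$. Then
$$(a\,m_F+b\,m_W)\,S+m_Wm_F\,\rho\in\mathcal R\,.$$
\end{Lemma}

\begin{proof}
Let $Y$ be the support of $S$, let $Y^\circ$ be its regular part and $\widetilde Y$ its normalization. For a current on $\widetilde Y\times\widetilde Y$, let $s_\#$ denote the direct image under $s$, each component being weighted by the product of the two multiplicities in $S$. The cycle in the statement is $s_\#[D']$, where
$$D'=a\,\widetilde Y\times\{y_0\}+b\,\{w_0\}\times\widetilde Y+(D-D_0)$$
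is effective. By \eqref{e:reg}, $[D']$ is a limit of K\"ahler forms
$$\Omega=\alpha(x)+\beta(y)+dd^cu\,,$$
with $\alpha,\beta$ area forms on $\widetilde Y$ and $u$ smooth. It suffices to show that $s_\#\Omega\in\mathcal R$ for each such $\Omega$.

\par We may assume that $u$ has compact support in $Y^\circ\times Y^\circ$. Indeed, logarithmic cut-offs give smooth functions $\chi_k:\widetilde Y\to[0,1]$ with compact support in $Y^\circ$ and tending to $1$ there, and smooth forms $\sigma_k\geq d\chi_k\wedge d^c\chi_k+|dd^c\chi_k|$ with $\int\sigma_k\to0$. The convex combinations of $\Omega$ and $\alpha+\beta$ are uniformly positive. By the Cauchy--Schwarz inequality there is a constant $K$, independent of $k$, such that
$$(\alpha+K\sigma_k)(x)+(\beta+K\sigma_k)(y)+dd^c\big(\chi_k(x)\chi_k(y)u\big)>0\,.$$
These forms tend weakly to $\Omega$.

\par Let $r:N\to Y^\circ$ be a smooth retraction of a neighborhood $N\subset M$ of $Y^\circ$ with $N\cap Y=Y^\circ$. Choose $\chi,\chi'\in C_c^\infty(N)$ with values in $[0,1]$, such that $\chi(x)\chi(y)=1$ on $\supp u$ and $\chi'=1$ on $\supp\chi$. For $\varepsilon>0$ and $K'>0$, define on $M\times M$ and on $M$
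$$U(x,y)=\chi(x)\chi(y)\,u(r(x),r(y))\,,$$
$$\widehat\alpha=\chi'\,r^*\alpha+\varepsilon\theta+K'\nu_Y\,,\qquad\widehat\beta=\chi'\,r^*\beta+\varepsilon\theta+K'\nu_Y\,.$$
We claim that for $K'$ large the $2$-form $\widehat\Omega=\widehat\alpha(x)+\widehat\beta(y)+dd^cU$ is strictly positive on every complex tangent line of $B\times B$. By compactness it is enough to check this on the lines spanned by vectors $(\xi,\xi')$ at $(x,y)$ such that $\nu_Y$ vanishes on $\xi$ and on $\xi'$. Each of $\xi,\xi'$ is then zero or tangent to $Y$.

\par If $x$ or $y$ lies outside $\supp\chi$, then $U$ vanishes near $(x,y)$, and the terms $\varepsilon\theta$ give strict positivity. Suppose now that $x,y\in\supp\chi$. If $\xi$ and $\xi'$ are both nonzero, the line is tangent to $Y^\circ\times Y^\circ$, where $\widehat\Omega\geq\Omega>0$. If $\xi=0$, then on this line
$$\widehat\Omega\geq\beta+\chi(x)\,dd^cu(r(x),\cdot)>0\,,$$
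because both $\beta$ and $\beta+dd^cu(r(x),\cdot)$ are positive. The case $\xi'=0$ is symmetric. This proves the claim.

\par It follows that for large $j$ the form $\widehat\Omega_j=\widehat\alpha(x)+\widehat\beta(y)+dd^c_jU$ is positive on the complex tangent lines of $B_j\times B_j$. Let $S_j\to S$ be effective cycles on $B_j$. Every $2$-form on a Riemann surface is closed and of type $(1,1)$. So on the product of the normalizations of two components of $S_j$, the form $\widehat\Omega_j$ is a closed semipositive $(1,1)$ form, and its class is a real combination of the two fiber classes. By Lemma \ref{L:ci},
$$s_*\big((S_j\times S_j)\wedge\widehat\Omega_j\big)\in\mathcal C(B_j)\,.$$
Letting $j\to\infty$ we get $s_\#\widehat\Omega\in\mathcal R$. The pull-back of $\widehat\Omega$ to $\widetilde Y\times\widetilde Y$ is
$$(\chi'\alpha+\varepsilon\theta)(x)+(\chi'\beta+\varepsilon\theta)(y)+dd^cu\,.$$
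It tends to $\Omega$ as $\varepsilon\to0$ and $\chi'\to1$ on $Y^\circ$. Hence $s_\#\Omega\in\mathcal R$.
\end{proof}

\par Let $\mathcal K\subset\mathcal Z$ be the convex cone generated by $\mathcal Z\cap\mathcal R$ and by all exchanges.

\begin{Lemma}\label{L:K}
Every effective cycle in $\mathcal K$ belongs to $\mathcal R$.
\end{Lemma}

\begin{proof}
Let $z=S+\sum_{i=1}^Nt_i\rho_i$ be effective, where $S\in\mathcal Z\cap\mathcal R$, $t_i>0$, and $\rho_i$ is an exchange with data $W_i,F_i,a_i,b_i$. By Lemma \ref{L:start} there is $G\in\mathcal Z\cap\mathcal R$ containing all $W_i,F_i$ with multiplicity at least $1$. Fix $\varepsilon>0$ and put
$$S_t=(1-t)S+tz+\varepsilon G\,,\qquad0\leq t\leq1\,.$$
Each $S_t$ contains $W_i$ and $F_i$ with multiplicity at least $\varepsilon$. If $S_t\in\mathcal R$, then Lemma \ref{L:exchange} and convexity give $S_t+\tau\rho_i\in\mathcal R$ for $0\leq\tau\leq\varepsilon/(a_i+b_i)$. Hence
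$$S_{t+h}=\frac1N\sum_{i=1}^N(S_t+Nh\,t_i\rho_i)\in\mathcal R$$
for $0\leq h\leq\min(h_0,1-t)$, where $h_0>0$ does not depend on $t$. Starting from $S_0\in\mathcal R$, we reach $z+\varepsilon G\in\mathcal R$ in finitely many steps. We then let $\varepsilon\to0$.
\end{proof}

\par From now on we also fix a test form:

\smallskip

(C) $\varphi$ is a smooth real $2$-form on $M$ with $\langle S,\varphi\rangle\geq0$ for all $S\in\mathcal R$.

\smallskip

\par By the Hahn--Banach theorem, it will be enough to prove that $\langle Z,\varphi\rangle\geq0$.

\begin{Lemma}\label{L:lambda}
There is a translation invariant linear form $\lambda$ on $\mathcal Z$ such that $\lambda\geq0$ on $\mathcal K$ and $\lambda(z)\leq\langle z,\varphi\rangle$ for all effective $z$.
\end{Lemma}

\begin{proof}
For $z\in\mathcal Z$ set
$$p(z)=\inf\big\{\langle z+z',\varphi\rangle:\ z'\in\mathcal K,\ z+z'\text{ effective}\big\}\,.$$
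We have $p<+\infty$ by Lemma \ref{L:start}, and $p(0)=0$ by Lemma \ref{L:K}. Since $p$ is subadditive and positively homogeneous, it is finite. Any linear form $\lambda\leq p$ satisfies the two inequalities.

\par Given an irreducible curve $W$ and $x\in B$, pick $o\in W$ and an irreducible curve $F$ through $o$ and $o+x$. Taking $D=\widetilde W\times\{y\}$ with $y$ over $o+x$, we see that $[W+x]-[W]$ is an exchange. So $\lambda([W+x])\geq\lambda([W])$, and equality holds by symmetry.
\end{proof}

\par Let $P:C\to B$ and $Q:F\to B$ be morphisms from smooth projective curves, and write $P+Q$ for the sum map on $C\times F$. If $D$ is an effective $\Q$-divisor on $C\times F$ cohomologous to $a\,C\times\{pt\}+b\,\{pt\}\times F$, then
\begin{equation}\label{e:exch}
a\,\lambda(P_*[C])+b\,\lambda(Q_*[F])\leq\lambda\big((P+Q)_*[D]\big)\,.
\end{equation}
Indeed, if $P$ or $Q$ is constant this is an equality. Otherwise we translate $Q$ so that the two images meet, and push $D$ forward to the product of their normalizations, where it defines an exchange.

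\par Let $\kk$ be an algebraic closure of $\C(t)$. A point $P\in B(\kk)$ is a morphism $C\to B$, where $C$ is a smooth projective curve with $\C(t)\subset\C(C)\subset\kk$. The cycle
$$z_P=\frac{P_*[C]}{[\C(C):\C(t)]}$$
does not depend on the choice of $C$, and every irreducible curve in $B$ is a positive multiple of some $z_P$. We put
$$\lambda(P)=\lambda(z_P)\,,\qquad e(P)=\langle z_P,\theta\rangle\,.$$
Both are functions on the $\Q$-vector space $\mathcal V=B(\kk)/B(\C)$. The function $e$ is a nonnegative quadratic form, since it is the normalized integral of $|dP|^2$. By Lemma \ref{L:lambda} there is $c_1>0$ such that
\begin{equation}\label{e:upper}
\lambda\leq c_1e\quad\text{on }\mathcal V\,.
\end{equation}

\begin{Lemma}\label{L:step}
Let $Q:F\to B$ be a morphism from a smooth projective curve of genus $\gamma\geq1$, and put $c=\gamma^2+1$. Let $Y=Q(\phi)$ with $\phi\in F(\kk)$, and let $\kappa>0$ be rational. Then there exist $X_1,\dots,X_N\in\mathcal V$ with $\frac1N\sum e(X_i)=c\,\kappa^{-2}e(Y)$ such that, for all $P\in\mathcal V$ and either choice of sign,
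\begin{equation}\label{e:step}
(1+\kappa)\,\lambda(P)+\Big(1+\frac c\kappa\Big)\lambda(\pm Y)\leq\lambda(P\pm Y)+\frac\kappa N\sum_{i=1}^N\lambda(P\pm X_i)\,.
\end{equation}
\end{Lemma}

\begin{proof}
If $\phi$ is constant we take $X_i=0$, so assume it is not. On $F\times F$ let $H_1=F\times\{pt\}$, $H_2=\{pt\}\times F$, and let $\Delta$ be the diagonal. For positive integers $n_1,n_2$, the map $(x,y)\mapsto n_1x+n_2y$ to the Jacobian of $F$ pulls the theta class back to
$$\gamma n_2^2H_1+\gamma n_1^2H_2+n_1n_2(H_1+H_2-\Delta)\,.$$
So $(1+\kappa')H_1+(1+\gamma^2/\kappa')H_2-\Delta$ is nef for every rational $\kappa'>0$. Taking $\kappa'$ slightly less than $\kappa$, we see that
$$(1+\kappa)H_1+(1+c/\kappa)H_2-\Delta$$
is ample. It is therefore the class of $r\Gamma$, for a rational $r>0$ and a smooth irreducible curve $\Gamma$. If $N$ and $N'$ are the degrees of $\Gamma$ over the first and the second factor, then $rN=\kappa$ and $rN'=c/\kappa$.

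\par Let $\psi_1,\dots,\psi_N\in F(\kk)$ be the points with $(\phi,\psi_i)\in\Gamma$, and set $X_i=Q(\psi_i)$. Choose a curve $C$ on which $P$, $\phi$ and all $\psi_i$ are defined. The divisor $D=(\phi\times{\rm id})^*(\Delta+r\Gamma)$ on $C\times F$ is the graph of $\phi$ plus $r$ times the sum of the graphs of the $\psi_i$. It is cohomologous to
$$(1+\kappa)\,C\times\{pt\}+(1+c/\kappa)(\deg\phi)\,\{pt\}\times F\,.$$
Now \eqref{e:exch}, applied to $P$ and $\pm Q$, gives \eqref{e:step}. The formula for $\sum e(X_i)$ follows from $\sum\deg\psi_i=N'\deg\phi$.
\end{proof}

\par We use this lemma twice, first with $\kappa\to0$ and then with $\kappa\to\infty$.

\begin{Lemma}\label{L:usc}
For every $P\in\mathcal V$ we have $\limsup_{e(X)\to0}\lambda(P+X)\leq\lambda(P)$.
\end{Lemma}

\begin{proof}
Let $Q:F\hookrightarrow B$ be a smooth complete intersection of very ample divisors, of dimension one. It generates $B$, so the sum map $\mu:F^g\to B$ is surjective and generically finite. By Kodaira's lemma there are $N_0>0$ and an effective $\Q$-divisor $E$ such that $N_0\,\mu^*\theta$ is cohomologous to $E+\sum_i{\rm pr}_i^*Q^*\theta$.

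\par Given $X\in\mathcal V$, represent $-X$ by a point of $B(\kk)$ outside $\mu(E)$, and lift it to $(\phi_1,\dots,\phi_g)\in F^g(\kk)$. The lifted curve is not contained in $E$. Hence the points $Y_i=Q(\phi_i)$ satisfy
$$X+Y_1+\ldots+Y_g=0\,,\qquad\sum_ie(Y_i)\leq N_0\,e(X)\,.$$
Also $\lambda(Y_i)$ is a fixed constant times $e(Y_i)$, since $z_{Y_i}$ is a multiple of $[F]$.

\par Suppose that $e(X)\leq\kappa^2$, with $\kappa\in(0,1]$ rational, and put $P_i=P+X+Y_1+\ldots+Y_i$. We apply \eqref{e:step} to $P_{i-1}$ and $Y_i$, and bound its last term by \eqref{e:upper}. This gives
$$(1+\kappa)\,\lambda(P_{i-1})\leq\lambda(P_i)+K\kappa\,,$$
with $K>0$ independent of $X$ and $\kappa$. Since $P_0=P+X$ and $P_g=P$, we obtain $\lambda(P+X)\leq(1+\kappa)^{-g}\lambda(P)+gK\kappa$.
\end{proof}

\begin{Lemma}\label{L:convex}
For all $P,Y\in\mathcal V$,
\begin{equation}\label{e:convex}
2\lambda(P)+\lambda(Y)+\lambda(-Y)\leq\lambda(P+Y)+\lambda(P-Y)\,.
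\end{equation}
\end{Lemma}

\begin{proof}
For $K>2c_1$ define
$$\lambda^K(P)=\sup_{X\in\mathcal V}\big(\lambda(P+X)-Ke(X)\big)\geq\lambda(P)\,.$$
By \eqref{e:upper}, the expression in parentheses is at most $2c_1e(P)-(K-2c_1)e(X)$. So $\lambda^K(P)$ is finite, and only those $X$ with $e(X)=O(1/K)$ matter. By Lemma \ref{L:usc}, $\lambda^K(P)\to\lambda(P)$ as $K\to\infty$.

\par Every $Y$ has the form required in Lemma \ref{L:step}: take for $F$ a curve of positive genus on which $Y$ is defined. We apply \eqref{e:step} at $P+X$ and average over the two signs. On the right-hand side we use
\begin{align*}
\lambda(P+X\pm Y)&\leq\lambda^K(P\pm Y)+Ke(X)\,,\\
\lambda(P+X\pm X_i)&\leq\lambda^K(P)+Ke(X\pm X_i)\,,
\end{align*}
together with the parallelogram law for $e$. We obtain
\begin{multline*}
(1+\kappa)\big(\lambda(P+X)-Ke(X)\big)+\Big(1+\frac c\kappa\Big)\frac{\lambda(Y)+\lambda(-Y)}2\\
\leq\frac{\lambda^K(P+Y)+\lambda^K(P-Y)}2+\kappa\,\lambda^K(P)+\frac{Kc\,e(Y)}\kappa\,.
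\end{multline*}
After taking the supremum over $X$, the terms $\kappa\,\lambda^K(P)$ cancel. We let $\kappa\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{Lemma}\label{L:q}
There is a linear form $q$ on $\mathcal Z$ such that $q\geq0$ on $\mathcal Z\cap\mathcal R$, $q\leq\lambda$ on effective cycles, and $P\mapsto q(z_P)$ is a quadratic form on $\mathcal V$.
\end{Lemma}

\begin{proof}
For $m\in\Z\setminus\{0\}$ let $\lambda_m(z)=m^{2-2g}\lambda([m]^*z)$. These linear forms are nonnegative on $\mathcal Z\cap\mathcal R$. The operator $[m]^*[m]_*$ is the sum of the translations by the $m$-torsion points, so
$$\lambda_m(P):=\lambda_m(z_P)=m^2\lambda(P/m)\leq c_1e(P)\,.$$
Thus on each effective cycle the $\lambda_m$ are bounded above, uniformly in $m$. They are also bounded below, because by Lemma \ref{L:start} any effective cycle can be completed by another one to an element of $\mathcal Z\cap\mathcal R$.

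\par Taking $Y=P$ in \eqref{e:convex} gives $\lambda(2P)\geq3\lambda(P)+\lambda(-P)$. So on effective cycles
$$\lambda_m\geq\tfrac34\,\lambda_{2m}+\tfrac14\,\lambda_{-2m}\,.$$
It follows that $\frac12(\lambda_{2^k}+\lambda_{-2^k})$ decreases on effective cycles, and converges to a linear form $q$. By induction on $k$ we also have
$$\lambda\geq\frac{1+2^{-k}}2\,\lambda_{2^k}+\frac{1-2^{-k}}2\,\lambda_{-2^k}\,.$$
Hence $q\leq\lambda$ on effective cycles.

\par As a function on $\mathcal V$, $q$ is even and $q(2P)=4q(P)$. Each $\lambda_m$ satisfies \eqref{e:convex}, so
$$2q(P)+2q(Y)\leq q(P+Y)+q(P-Y)\,.$$
Replacing $(P,Y)$ by $(P+Y,P-Y)$ gives the reverse inequality. So $q$ obeys the parallelogram law and is a quadratic form.
\end{proof}

\begin{Lemma}\label{L:num}
The value $q(z)$ depends only on the homology class of $z\in\mathcal Z$.
\end{Lemma}

\begin{proof}
For a smooth projective curve $C$ with Jacobian $J_C$, we identify the morphisms $C\to B$ modulo translations with $\Hom(J_C,B)$. By Lemma \ref{L:q} there is a symmetric bilinear form $(\cdot,\cdot)_C$ on $\Hom(J_C,B)\otimes\Q$ with $(P,P)_C=q(P_*[C])$. For a finite morphism $\phi:C'\to C$ we have
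\begin{equation}\label{e:deg}
(P\phi_*,Q\phi_*)_{C'}=(\deg\phi)\,(P,Q)_C\,.
\end{equation}
We claim that for $P'\in\Hom(J_{C'},B)$,
\begin{equation}\label{e:proj}
(P',Q\phi_*)_{C'}=(P'\phi^*,Q)_C\,.
\end{equation}
If $\phi$ is Galois, then $\phi^*\phi_*$ is the sum of the deck transformations. These preserve $(\cdot,\cdot)_{C'}$ and fix $Q\phi_*$, so \eqref{e:proj} follows from \eqref{e:deg}. In general, choose $\chi:C''\to C'$ with $\phi\chi$ Galois. Then apply the Galois case to $P'\chi_*$, and use \eqref{e:deg} and $\chi_*\chi^*=\deg\chi$.

\par Let $F$ be another smooth projective curve. Every homomorphism $h:J_C\to J_F$ is induced by a correspondence \cite[\S11.5]{BL04}. That is, $h$ is an integral combination of maps $\psi_*\phi^*$, where $\phi:\Gamma\to C$ and $\psi:\Gamma\to F$ are finite. We identify Jacobians with their duals, so that the dual of $\psi_*\phi^*$ is $\phi_*\psi^*$. Using \eqref{e:proj} twice we get
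$$(P,Qh)_C=(P\widehat h,Q)_F\,,\qquad P\in\Hom(J_C,B),\ Q\in\Hom(J_F,B)\,.$$

\par Now fix $F$ and a surjective $Q:J_F\to B$, and let $\sigma\in\Hom(B,J_F)\otimes\Q$ be a right inverse of $Q$. With $h=\sigma P$ we find
$$q(P_*[C])=(P,Q\sigma P)_C=(P\widehat P\,\widehat\sigma,Q)_F\,.$$
The homomorphism $P\widehat P:\widehat B\to B$ is determined by its action $H^1(B,\Z)\to H_1(B,\Z)$ on homology. Up to a universal sign, this action is the cap product with the class of $P_*[C]$. Therefore $q$ vanishes on homologically trivial cycles with rational coefficients. These span all homologically trivial cycles over $\R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:def}]
By Lemma \ref{L:start}, $Z$ is homologous to a cycle $G\in\mathcal Z\cap\mathcal R$. Let $\varphi$ satisfy (C). By Lemmas \ref{L:lambda}, \ref{L:q} and \ref{L:num},
$$\langle Z,\varphi\rangle\geq\lambda(Z)\geq q(Z)=q(G)\geq0\,.$$
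Since $\mathcal R$ is a closed convex cone, the Hahn--Banach theorem gives $Z\in\mathcal R$. Effective cycles are dense in $\mathcal C(B_j)$, so the theorem follows.
\end{proof}

\begin{Remark}
The group law is essential to this method. It provides the surfaces $\widetilde W\times\widetilde F\to B$ of Lemma \ref{L:exchange}, on which any given curve $W$ is nef. We do not address here the approximation problem on projective manifolds other than those of Theorem \ref{T:quot}.
\end{Remark}

\begin{thebibliography}{CM13}

\bibitem[AB19]{AB19} K. Adiprasito and F. Babaee, {\em Convexity of complements of tropical varieties, and approximations of currents}, Math. Ann. {\bf 373} (2019), 237--251.

\bibitem[BH17]{BH17} F. Babaee and J. Huh, {\em A tropical approach to a generalized Hodge conjecture for positive currents}, Duke Math. J. {\bf 166} (2017), 2749--2813.

\bibitem[Be86]{B86} A. Beauville, {\em Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. {\bf 273} (1986), 647--651.

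\bibitem[BL04]{BL04} C. Birkenhake and H. Lange, {\em Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[Bu84]{Bu84} D. L. Burkholder, {\em Boundary value problems and sharp inequalities for martingale transforms}, Ann. Probab. {\bf 12} (1984), 647--702.

\bibitem[Ca23]{Ca23} S. Cattalani, {\em Coarsely holomorphic curves and symplectic topology}, arXiv:2311.08467.

\bibitem[CM13]{CM13} D. Coman and G. Marinescu, {\em On the approximation of positive closed currents on compact K\"ahler manifolds}, arXiv:1302.0292.

\bibitem[D82]{D82} J.-P. Demailly, {\em Courants positifs extr\'emaux et conjecture de Hodge}, Invent. Math. {\bf 69} (1982), 347--374.

\bibitem[D93]{D93} J.-P. Demailly, {\em Monge-Amp\`ere operators, Lelong numbers and intersection theory}, in: Complex analysis and geometry, Plenum, 1993, 115--193.

\bibitem[DS04]{DS04} T.-C. Dinh and N. Sibony, {\em Regularization of currents and entropy}, Ann. Sci. \'Ecole Norm. Sup. {\bf 37} (2004), 959--971.

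\bibitem[DS07]{DS07} T.-C. Dinh and N. Sibony, {\em Pull-back of currents by holomorphic maps}, Manuscripta Math. {\bf 123} (2007), 357--371.

\bibitem[DuS95]{DS95} J. Duval and N. Sibony, {\em Polynomial convexity, rational convexity, and currents}, Duke Math. J. {\bf 79} (1995), 487--513.

\bibitem[F69]{F69} H. Federer, {\em Geometric measure theory}, Springer, 1969.

\bibitem[G99]{G99} V. Guedj, {\em Approximation of currents on complex manifolds}, Math. Ann. {\bf 313} (1999), 437--474.

\bibitem[M59]{M59} T. Matsusaka, {\em On a characterization of a Jacobian variety}, Mem. Coll. Sci. Univ. Kyoto Ser. A {\bf 32} (1959), 1--19.

\bibitem[SZ99]{SZ99} B. Shiffman and S. Zelditch, {\em Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. {\bf 200} (1999), 661--683.

\bibitem[Y78]{Y78} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

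\end{thebibliography}

\end{document}
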